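\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\Sc}{\operatorname{Sc}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\hn}{\widehat\nabla}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\e}{\epsilon}

\title[The descent theorem for scalar curvature]{The descent theorem for scalar curvature on Lie algebroids and singular foliations}
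\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that lower bounds for the scalar curvature of a Lie algebroid descend to its base, up to an explicit and sharp contribution of the isotropy. In particular, a closed manifold has a metric of positive scalar curvature if it is the base of a Lie algebroid of positive scalar curvature whose isotropy algebras contain no $\su(2)$. The anchor may have varying rank, and no integrability or spin condition is needed. The proof stretches the metric of the algebroid until its action on the conormal spaces of the orbits is almost isometric.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The best known geometric application of the longitudinal index theorem of Connes and Skandalis \cite{CS} concerns scalar curvature. Combining it with the transverse fundamental class, Connes \cite{Co} showed that a closed oriented manifold has vanishing $\hat A$-genus if it carries a spin foliation whose leaves have positive scalar curvature. Zhang \cite{Zh} reached the same conclusion when the manifold, rather than the foliation, is spin. Behind both results stands a question recorded by Zimmer \cite[Remark C14]{MS} and taken up by Gromov \cite[\S3.15]{Gr}: does the manifold itself carry a metric of positive scalar curvature? Zhang's theorem gives a positive answer for simply connected manifolds of dimension at least five.

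Pflaum, Posthuma and Tang \cite{PPT} carried the cohomological index theorem from foliations to Lie groupoids. They pair the index of an invariant elliptic operator with differentiable cocycles and compute the result in Lie algebroid cohomology. The transverse fundamental class is not among these cocycles. Connes' construction of that class needs a normal bundle, which does not exist when the orbits have varying dimension. Thus the principal application of the foliation index theorem has lacked a counterpart for Lie groupoids. We supply one by constructing a metric on the base, so that every obstruction to positive scalar curvature applies at once.

Some condition on the isotropy is unavoidable, because the bundle of Lie algebras $M\times\su(2)$ has positive scalar curvature for every $M$. For a Euclidean space $(\h,g)$ with a skew bracket, whose structure constants in an orthonormal basis are $c_{ij}^k$, put
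\[
 \kappa(\h,g)=\kappa(c):=-\tfrac14\sum (c_{ij}^k)^2-\tfrac12\sum c_{ij}^kc_{ik}^j .
\]
For a unimodular Lie algebra this is the scalar curvature. For a Lie algebroid $A\to M$ with metric $g$ and isotropy algebras $\g_m$, define
\[
 \kappa_g(m):=\sup\big\{\kappa(\h,g')\ \big|\ \h\subset\g_m\text{ a subalgebra},\ g'\ge g|_\h\big\}\ \ge 0 .
\]
For a Lie algebra $\g_m$ containing no $\su(2)$, this number is zero (Lemma \ref{lem:iso}).

\begin{thma}{\em
Let $A$ be a Lie algebroid over a closed manifold $M$, let $g_0$ be a metric on $A$, and let $\varphi\ge\kappa_{g_0}$ be a continuous function. For every $\eta>0$ there are a Riemannian metric $\bar g$ and a one-form $\bar\xi$ on $M$ with
\[
 \Sc_{\bar g}+2\dv\bar\xi-|\bar\xi|^2>\Sc_{g_0}-\varphi-\eta .
\]
If $\Sc_{g_0}>\varphi$, then $M$ has a metric of positive scalar curvature. In particular this holds if $\Sc_{g_0}>0$ and no isotropy algebra contains $\su(2)$.
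}\end{thma}

The term $\kappa_{g_0}$ cannot be lowered in general, see Section \ref{sec:ex}. The Jacobi identity plays no role in the proof of the inequality, which therefore applies to arbitrary singular foliations as well. The case of an injective anchor is Zimmer's question.

Write $S(g,\xi)=\Sc_g+2\dv\xi-|\xi|^2$. For exact $\xi$ this is Perelman's weighted scalar curvature \cite{Pe}. Given a representation $(E,D)$ of $A$ and a metric $\sigma$ on $E$, the one-form $\beta_\sigma=-\frac12\sigma^{-1}D\sigma$ measures the failure of $\sigma$ to be invariant. The analytic core of the paper is that this failure can be made negligible by enlarging the metric of $A$. We use the terminology of Section \ref{sec:alg}.

\begin{thmb}{\em
Let $A$ be an almost Lie algebroid over a compact invariant set $Z$, with metric $g_0$, one-form $\xi_0$ and representation $E$. For all $\lambda,\eta>0$ there are a continuous path $(g_t,\xi_t)$, $t\in[0,1]$, starting at $(g_0,\xi_0)$, and a metric $\sigma$ on $E$, all $A$-smooth, such that
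\begin{gather*}
 g_t\ge g_0,\qquad S(g_t,\xi_t)\ge S(g_0,\xi_0)-\eta,\\
 S(g_1,\xi_1)\ge S(g_0,\xi_0)-\eta+\lambda|\beta_\sigma|^2_{g_1}.
\end{gather*}
}\end{thmb}

The motivation for Theorem B is the flow $\dot g=\beta\otimes\beta$, coupled to the harmonic map heat flow for $\sigma$. By the Bochner formula of Eells and Sampson \cite{ES}, a quantity of the form $S-c|\beta|^2$ increases along it, much as in the harmonic Ricci flow \cite{Mu}. We do not know that this flow exists for all time. We replace it by a discrete scheme, built from scalar equations of Jang type \cite{SY}, whose step size does not depend on the geometry already created.

Stretching a metric by graph deformations, one component at a time and with control of the weighted scalar curvature, is the method of \cite[\S4]{HA}. There the target is Euclidean. Here it is the symmetric space of inner products used by Connes, and there is no global set of components, so the errors of the individual deformations have to cancel. To pass to singular orbits we apply Theorem B on the Nash blow-up of each stratum, a construction used for singular foliations in \cite{Mo}. The last step is a version of Cheeger's deformation \cite{Ch}. We make no claim about the higher indices of \cite{PPT} themselves.

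Section \ref{sec:weighted} collects the local formulas, and Section \ref{sec:pde} solves the scalar equation. Theorem B is proved in Section \ref{sec:stretch}. Section \ref{sec:sing} deals with the jumps in the rank of the anchor, and Section \ref{sec:descent} completes the proof of Theorem A. Examples are given in Section \ref{sec:ex}.

\section{Weighted scalar curvature}\label{sec:weighted}

\subsection{Almost Lie algebroids}\label{sec:alg}
An \emph{almost Lie algebroid} is a vector bundle $A$ of rank $r$, with an anchor $\rho$ and a skew bracket satisfying the Leibniz rule and $\rho[X,Y]=[\rho X,\rho Y]$. We write $Xf$ for $\rho(X)f$. Forms are sections of $\bigwedge A^*$, and $d^2f=0$ for functions $f$. A \emph{subalgebra} of $\g_m=\ker\rho_m$ is a subspace closed under the induced bracket.

We allow the identity $\rho[X,Y]=[\rho X,\rho Y]$ to hold only on a compact subset $Z$ of the base that is preserved by the flows of all $\rho X$. We then speak of an almost Lie algebroid \emph{over} $Z$. A section over $Z$ is \emph{$A$-smooth} if all its iterated derivatives along $A$ exist and are continuous on $Z$. The $C^k$-norms refer to these derivatives. Paths $(g_t,\xi_t)$ are continuous for the $C^2\times C^1$-topology.

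A metric $g$ on $A$ has a Levi-Civita $A$-connection $\nabla$, given by the Koszul formula, and hence curvatures $\Ric$ and $\Sc$. We identify $A$ with $A^*$ and put $\dv X=\tr\nabla X$ and $\tr(\nabla X)^2=\sum\nabla_iX_j\nabla_jX_i$. By the definition of curvature,
\begin{equation}\label{ricci}
 \dv(\nabla_XX)=\tr(\nabla X)^2+\Ric(X,X)+X(\dv X).
\end{equation}
For a one-form $\xi$ put $\delta X=\dv X-\xi(X)$. Every operator $\delta$ with $\delta(fX)=f\delta X+Xf$ is of this form. Directly from the definition,
\begin{equation}\label{shift}
 S(g,\xi+U)=S(g,\xi)+2\delta U-|U|^2 .
\end{equation}

Sum \eqref{ricci} over an orthonormal frame $e_i$ with structure functions $c$. We have $\sum\nabla_{e_i}e_i=-\sum(\dv e_i)e_i$, and the Koszul formula gives $\sum\tr(\nabla e_i)^2=-\kappa(c)$. Therefore
\begin{equation}\label{frame}
 S(g,\xi)=-\sum_i\big(2e_i(\delta e_i)+(\delta e_i)^2\big)+\kappa(c).
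\end{equation}
Suppose the frame splits into two parts, indexed by $H$ and $K$, and the second spans an ideal. Sorting the terms gives
\begin{equation}\label{ideal}
 \kappa(c)=\kappa(c_{HH}^H)+\kappa(c_{KK}^K)-\tfrac14|c_{HH}^K|^2-\sum_{i\in H}|\operatorname{Sym}c_{iK}^K|^2 .
\end{equation}

\subsection{Graph deformations}
For closed $\alpha$ and $\xi=s=0$, the next lemma is the identity of Schoen and Yau \cite{SY}.

\begin{lemma}\label{lem:graph}
Let $\alpha$ be a one-form and $s$ a function. Put
\begin{gather*}
 W=\sqrt{1+|\alpha|^2},\qquad X=\alpha/W,\qquad H=\delta X+s/W,\\
 g'=g+\alpha\otimes\alpha,\qquad \xi'=\xi+d\log W+s\alpha .
\end{gather*}
Then $g'^{-1}=g^{-1}-X\otimes X$, $\ \delta'=\delta-s\alpha$, and
\[
 S(g',\xi')=S(g,\xi)+G+2X(H)+H^2-s^2,
\]
where $G\ge-|d\alpha|^2$ and $|G-\tr(\nabla\alpha)^2|\le C|\alpha|^2|\nabla\alpha|^2$, with $C=C(r)$.
\end{lemma}

\begin{proof}
The first two claims are immediate. Let $a=g'^{-1}$, $f=\log W$ and $\Gamma=\nabla'-\nabla$. Then $\Gamma_{ik}^k=f_i$ and
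\[
 \Ric'_{ij}=\Ric_{ij}+\nabla_k\Gamma^k_{ij}-\nabla_if_j+\Gamma_{ij}^kf_k-\Gamma_{ik}^l\Gamma_{jl}^k .
\]
Contract with $a$ and use $\nabla'a=0$, which gives in particular $a^{ij}\Gamma_{ij}^k=-\nabla_ia^{ik}-a^{ik}f_i$. One obtains
\[
 S(g',\xi+df)=a^{ij}\Ric_{ij}-\nabla_i\nabla_ja^{ij}+2\dv(a\xi)-a(\xi,\xi)+Q,
\]
where $Q=a^{ij}\Gamma_{ik}^l\Gamma_{jl}^k$. Insert $a=g^{-1}-X\otimes X$ and use \eqref{ricci}:
\[
 S(g',\xi+df)=S(g,\xi)+G+2X(\delta X)+(\delta X)^2,\qquad G=\tr(\nabla X)^2+Q .
\]
Adding $s\alpha$ to the one-form contributes $2\delta(sX/W)-s^2|\alpha|^2/W^2$ by \eqref{shift}. This yields the stated formula.

To compute $G$ at a point, take an orthonormal frame with $\alpha=|\alpha|e_1$, and let $m,n\ge2$. Put $x_m=\nabla_m\alpha_1$, let $\Sigma$ be the symmetric part of $\nabla\alpha$, and let $F=d\alpha$. Up to symmetry, the nonzero symbols $\Gamma_{ij,k}=g'_{kl}\Gamma_{ij}^l$ are $|\alpha|$ times
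\[
 \Sigma_{11},\quad F_{1m},\quad x_m,\quad \tfrac12F_{mn},\quad\Sigma_{mn},
\]
for $(ij,k)=(11,1),(11,m),(1m,1),(1m,n),(mn,1)$ respectively. Moreover $\nabla_kX_1=W^{-3}\nabla_k\alpha_1$ and $\nabla_kX_m=W^{-1}\nabla_k\alpha_m$. Hence
\[
 G=\frac{\Sigma_{11}^2}{W^4}+\sum_m\frac{(1+W^{-2})x_m^2+2x_mF_{1m}}{W^2}
 +\sum_{m,n}\Big(\frac{\Sigma_{mn}^2}{W^2}-\frac{F_{mn}^2}4\Big).
\]
Both estimates follow from this expression.
\end{proof}

\subsection{Representations}\label{sec:rep}
A \emph{representation} is a smooth vector bundle $E$ with an $A$-connection $D$ that is flat over $Z$. A metric $\sigma$ on $E$ splits it as $D=\nabla+\beta$. Here $\nabla$ is a metric connection, and $\beta=\beta_\sigma$ takes values in the bundle $V$ of $\sigma$-symmetric endomorphisms, which carries the trace inner product. Flatness means
\begin{equation}\label{flat}
 d^\nabla\beta=0,\qquad R^\nabla(x,y)=-[\beta(x),\beta(y)].
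\end{equation}
For $v\in\Gamma(V)$, let $\sigma'=\sigma(e^{-v}\cdot,e^{-v}\cdot)$, and identify $(E,\sigma')$ with $(E,\sigma)$ by $e^{v}$. Taking the symmetric and skew parts of $e^{-v}De^v$ gives
\begin{equation}\label{gauge}
\begin{split}
 \beta'&=\cosh(\ad v)\beta+\frac{\sinh\ad v}{\ad v}\nabla v,\\
 \nabla'-\nabla&=-\tanh(\tfrac12\ad v)(\beta+\beta').
\end{split}
\end{equation}

Fix a smooth metric $\sigma_0$ and an isometric embedding $\iota_0$ of its bundle $V_0$ into a trivial bundle $\R^K$. For any other $\sigma$, the identification above turns $\iota_0$ into an isometric embedding $\iota:V\to\R^K$. Since $|\tanh|\le1$, we have $|\nabla_x\iota|\le Cb(x)$, where
\[
 b(x)=|\beta(x)|+|\beta_{\sigma_0}(x)|+|\nabla^0_x\iota_0| .
\]
With $\Pi=1-\iota\iota^*$, consider the metric connection $\hn=\iota\nabla\iota^*+\Pi\, d\,\Pi=d+\omega$ on $\R^K$. It preserves $\iota V$ and restricts there to $\nabla$. Its curvature $\Omega$ is the direct sum of $\ad R^\nabla$ and $\Pi\,d\Pi\wedge d\Pi$. Hence
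\begin{equation}\label{omega}
 |\omega(x)|\le Cb(x),\qquad|\Omega(x,y)|+|d\omega(x,y)|\le Cb(x)b(y),
\end{equation}
with $C$ depending only on $K$ and the rank of $E$.

Let $X=(X_1,\dots,X_K)$ be sections of $A$, with components $X^i\in\R^K$ in an orthonormal frame. Put
\[
 \omega(X)=\sum_i\omega_iX^i\in\R^K,\qquad U(X)=\sum_a\omega(X)_aX_a .
\]
Because $\omega_i$ is skew, with summation over $i,j$,
\begin{equation}\label{divU}
 \delta U(X)=\la\omega(X),\delta X\ra+\tfrac12\la X^i,d\omega_{ij}X^j\ra-\la\omega_jX^i,\nabla_iX^j\ra .
\end{equation}
Expand $\hn X=\nabla X+\omega X$ and use $d\omega_{ij}=\Omega_{ij}-[\omega_i,\omega_j]$. This gives
\begin{multline}\label{cov}
 \tr(\nabla X)^2-2\delta U(X)\\
 =\tr(\hn X)^2-\la X^i,\Omega_{ij}X^j\ra-2\la\omega(X),\delta X\ra-|\omega(X)|^2 .
\end{multline}
For $Y=\iota\beta$, the curvature term has a sign. By \eqref{flat},
\begin{equation}\label{sign}
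 -\la Y^i,\Omega_{ij}Y^j\ra=\sum_{i,j}|[\beta_i,\beta_j]|^2\ge0 .
\end{equation}

\section{A prescribed divergence equation}\label{sec:pde}

\subsection{Linear theory}
Let $V_1,\dots,V_r$ be the anchors of a local frame, and let $\phi_z(t)=\exp(\sum t_iV_i)z$ for $z\in Z$ and $t$ in a small ball $B\subset\R^r$. By involutivity, $\partial_j\phi_z=\sum_k M_{jk}V_k$. The matrix $M$ is found by solving a linear ordinary differential equation involving the structure functions, and it is the identity at $t=0$. So the $V_i$ lift to a frame on $B$, with $C^\infty$-bounds uniform in $z$ (compare \cite{AS}). An equation that is elliptic along $A$ thus lifts to a uniformly elliptic equation on $B$, and the interior estimates of \cite{GT} apply uniformly.

Let $\mathcal C^k$ be the Banach space of continuous $u$ on $Z$ for which the $u\circ\phi_z$ are bounded in $C^{k,1/2}(B)$. By interpolation, their derivatives along $A$ up to order $k$ are continuous on $Z$.

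Every operator $a^{ij}\nabla_i\nabla_j+b^i\nabla_i-c$ with coefficients in $\mathcal C^0$, $a>0$ and $c>0$ is an isomorphism $\mathcal C^2\to\mathcal C^0$. Indeed, the maximum principle on $Z$ and the Schauder estimates give the a priori bound. By the method of continuity, it then suffices to invert $1-\sum V_i^2$, where the $V_i$ now come from finitely many smooth sections spanning $A$. The diffusion $z_t$ generated by $\sum V_i^2$ preserves $Z$ and depends continuously on its starting point. Hence $u=\mathbb E\int_0^\infty e^{-t}f(z_t)\,dt$ is continuous. Its lifts solve the lifted equation, so $u\in\mathcal C^2$ when $f\in\mathcal C^0$.

\subsection{The nonlinear equation}
\begin{proposition}\label{prop:pde}
Let $g,\xi$, a one-form $Y$ and a function $s$ be $A$-smooth. Let $h:(-\ell,\ell)\to\R$ be a smooth bijection with $h(0)=0$ and $\inf h'>0$. There is a unique $A$-smooth $w:Z\to(-\ell,\ell)$ such that, for $\alpha=Y+dw$ and in the notation of Lemma \ref{lem:graph},
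\[
 \delta X+s/W=h(w).
\]
It depends continuously on the data.
\end{proposition}

\begin{proof}
Replace $(Y,s)$ by $(tY,ts)$, so that $w=0$ is a solution for $t=0$. The linearization is an operator of the type just considered. It therefore suffices to prove a priori estimates. Constants may depend on the data.

At a maximum of $w$ we have $dw=0$ and $\nabla^2w\le0$, so $h(w)\le C$. The same argument applies at a minimum. Thus $w$ stays in a compact subinterval.

For the gradient, put $F=dY$. A computation gives
\[
 \nabla_XX=g'^{-1}d\log W+W^{-1}i_XF .
\]
At a maximum of $W$, the first term vanishes and has nonpositive divergence. There we also have $\nabla X=\nabla\alpha/W$, so $\tr(\nabla X)^2\ge|\nabla X|^2-C$. The second term has divergence at most $C(1+|\nabla X|)$. Hence \eqref{ricci} gives $X(\dv X)\le C$ at this point. On the other hand, $\dv X=h(w)+\xi(X)-s/W$ gives $X(\dv X)\ge h'(w)X(w)-C$ there. Since $X(w)\ge(|\alpha|^2-|\alpha||Y|)/W$, we conclude that $W\le C$.

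The equation is now uniformly elliptic. The interior H\"older estimate for the gradient \cite[Chap.~13]{GT} and the Schauder estimates bound all derivatives. Uniqueness follows from the maximum principle, and continuity from the implicit function theorem.
\end{proof}

\section{The stretching theorem}\label{sec:stretch}

\subsection{A single step}
Theorem B is invariant under scaling of $g_0$, once $\eta$ is rescaled. We may therefore assume $|\beta_{\sigma_0}(x)|+|\nabla^0_x\iota_0|\le|x|_{g_0}$. A \emph{state} is an $A$-smooth triple $(g,\xi,\sigma)$. It is \emph{$(\theta,\e)$-tame} if
\[
 g\ge g_0\qquad\text{and}\qquad\e^2|\beta(x)|^2\le\theta|x|_g^2\quad\text{for all }x\in A .
\]

\begin{proposition}\label{prop:step}
For each $c_0\in(0,1]$ there are $c_1>0$ and a function $F\ge0$ on $[0,\infty)$, with $F(t)=c_0t$ for $t\le1$, which have the following property. Let $\eta>0$, let $\theta>0$ be sufficiently small, and let $0<\e\le\theta$. Then every $(\theta,\e)$-tame state gives rise to a $(\theta,\e)$-tame state $(g',\xi',\sigma')$ with $g'\ge g$ and
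\[
 S(g',\xi')-F(|\beta'|^2_{g'})\ge S(g,\xi)-F(|\beta|_g^2)+\e^2\big(c_1|\beta|_g^4-\eta\big).
\]
For a fixed state, $(g',\xi')$ depends continuously on $\e$ and tends to $(g,\xi)$ as $\e\to0$.
\end{proposition}

The essential point is that $\theta$ does not depend on the state. The proof occupies the next three subsections.

\subsection{The construction}
Replace $g$ by $\e^{-2}g$, and put $m=|\beta|+\e$. Tameness now gives $|\beta(x)|^2\le\theta|x|^2$. The letters $c,C$ denote positive constants depending only on $r$, $K$ and the rank of $E$. By \eqref{omega},
\[
 m^2\le C\theta,\qquad|\omega|\le Cm,\qquad|\Omega|+|d\omega|\le Cm^2 .
\]

We make the following choices, in this order. First take $\ell$ and $\gamma$ small, depending only on such constants. Put $h(w)=c_0w(1-w^2/\ell^2)^{-2}$. For some $C_0=C_0(c_0,\ell)$,
\begin{equation}\label{h}
 |h|\ge c_0|w|,\qquad0\le h'-c_0\le C_0|h|^{3/2},\qquad|h-c_0w|\le C_0h^2 .
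\end{equation}
Next take $\Lambda$ large, depending on $C_0$. Finally choose $L\geq 2$ and a smooth nondecreasing function $\mu$ with
\[
 \mu=c_0\text{ on }[0,1],\qquad\mu=\Lambda\text{ on }[L^2/4,\infty),\qquad t\mu'(t)\le\gamma c_0 .
\]
Let $F(t)=\int_0^t\mu$. We write $C_*$ for constants depending on all these choices, and $o(1)$ for quantities tending to $0$ with $\theta$, uniformly in $\e$ and in the state. Put $\Phi(g,\beta)=\e^2F(|\beta|_g^2/\e^2)$. In the new units we have to prove
\begin{equation}\label{goal}
 \mathcal E:=S(g',\xi')-S(g,\xi)-\Phi(g',\beta')+\Phi(g,\beta)\ge c_1|\beta|^4-o(\e^4).
\end{equation}

Let $Y=\iota\beta=(Y_1,\dots,Y_K)$ and $s=\omega(Y)$. By \eqref{flat} we have $dY=-\omega\wedge Y$, so
\[
 |s|+|dY|\le Cm|\beta| .
\]
Start from $(g^{(0)},\xi^{(0)})=(g,\xi)$. For $a=1,\dots,K$, apply Proposition \ref{prop:pde} to $(g^{(a-1)},\xi^{(a-1)},Y_a,s_a)$ and the function $\theta h$. This yields $w_a$, $\alpha_a=Y_a+dw_a$, $X_a$ and $H_a=\theta h(w_a)$. Lemma \ref{lem:graph} then defines $(g^{(a)},\xi^{(a)})$ and $G_a$. With $g'=g^{(K)}=g+\sum\alpha_a\otimes\alpha_a$, we get
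\begin{multline}\label{sum}
 S(g',\xi^{(K)})-S(g,\xi)\\
 =\sum_aG_a+2\theta\sum_ah'(w_a)X_a(w_a)+|H|^2-|s|^2 .
\end{multline}

From now on, norms, $\nabla$ and $\delta$ refer to $(g,\xi)$ unless indicated otherwise. Write
\[
 \mu_\alpha=\mu(|\alpha|^2/\e^2),\qquad \mu_\beta=\mu(|\beta|^2/\e^2),\qquad \vartheta=\theta^{1/5}.
\]
Fix a smooth cutoff $0\le\psi\le1$ that equals $1$ on $[0,4]$ and $0$ on $[9,\infty)$. Define
\begin{gather*}
 U_1=\psi\Big(\frac{|\alpha|^2}{L^2\e^2}\Big)U(X),\qquad
 U_2=\theta\,\psi\Big(\frac{|\alpha|^2}{\vartheta^2}\Big)(\mu_\alpha-c_0)\sum_aw_aX_a,\\
 \xi'=\xi^{(K)}+g'(U_2-U_1,\cdot),\qquad\sigma'=\sigma(e^{-v}\cdot,e^{-v}\cdot),\quad v=\theta\iota^*w .
\end{gather*}
By \eqref{shift},
\begin{equation}\label{last}
 S(g',\xi')-S(g',\xi^{(K)})=2\delta^{(K)}(U_2-U_1)-|U_2-U_1|^2_{g'} .
\end{equation}

\subsection{Tameness and continuity}
Since $\nabla v=\theta\iota^*(dw+\omega w)$, formula \eqref{gauge} gives
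\begin{equation}\label{beta}
\begin{split}
 \beta'(x)={}&\beta(x)+\theta\iota^*\big(dw(x)+\omega(x)w\big)\\
 &+O\big(\theta^2|w|^2(|\beta(x)|+|\nabla_xv|)\big).
\end{split}
\end{equation}
Here $\beta+\theta\iota^*dw=(1-\theta)\beta+\theta\iota^*\alpha$, while $|\omega(x)w|\le C\ell\sqrt\theta\,|x|$. For small $\ell$ and $\theta$ we obtain
\[
 |\beta'(x)|\le(1-\tfrac34\theta)\sqrt\theta\,|x|+\tfrac{11}{10}\theta|\alpha(x)| .
\]
The Cauchy--Schwarz inequality now gives $|\beta'(x)|^2\le\theta(|x|^2+|\alpha(x)|^2)=\theta|x|^2_{g'}$. So the new state is tame.

Continuity in $\e$ follows from Proposition \ref{prop:pde}. For the limit, fix the state and $\theta$, and let $\e\to0$. In the rescaled units, $Y$ and $\xi$ are $O(\e)$, while $s$ and all derivatives of $Y,\xi,s$ are $O(\e^2)$. The maximum principle gives $w_a=O(\e^2)$. The interior estimates on unit balls give the same bound for the derivatives of $w_a$, by induction on $a$. Hence $g'-g=O(\e^2)$, and $\nabla g'$, $\nabla^2g'$, $\xi'-\xi$ and $\nabla(\xi'-\xi)$ are $O(\e^3)$. In the original units, $(g',\xi')\to(g,\xi)$ in $C^2\times C^1$.

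\subsection{The main estimate}
We first record some facts. In the metric $g^{(a-1)}$ we have $X_a(w_a)=\la\alpha_a,\alpha_a-Y_a\ra/W_a\ge-|Y_a|^2/4$. By \eqref{h} and Young's inequality,
\begin{equation}\label{pin}
 2\theta\sum h'(w_a)X_a(w_a)\ge2\theta c_0\sum X_a(w_a)-\tfrac18|H|^2-C_1\theta^{-2}|\beta|^8,
\end{equation}
where $C_1$ depends on $C_0$ but not on $\Lambda$.

Where $|\alpha|\le3\vartheta$, the connections of the metrics $g^{(a)}$ differ by $O(|\alpha||\nabla\alpha|)$. Also $\delta^{(a)}=\delta-\sum_{b\le a}s_b\alpha_b$. Therefore, in this region,
\begin{equation}\label{small}
\begin{gathered}
 X=\alpha+O(|\alpha|^3),\qquad\nabla X=\nabla\alpha+O(|\alpha|^2|\nabla\alpha|),\\
 \delta X,\ \delta^{(K)}X=H-s+O(|s||\alpha|^2),\\
 \sum G_a=\tr(\nabla\alpha)^2+O(|\alpha|^2|\nabla\alpha|^2)\ge\tfrac12|\nabla\alpha|^2-Cm^2|\beta|^2 .
\end{gathered}
\end{equation}
The last inequality uses $d\alpha=dY$. We now prove \eqref{goal} point by point.

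\subsubsection*{Points with $|\alpha|\ge\vartheta$}
Here $U_1=0$ nearby. Let $a$ be the first index with $|\alpha_a|\ge\vartheta/\sqrt K$. Then $g^{(a-1)}\le2g$. Since $|Y|\le C\sqrt\theta=o(\vartheta)$, we get $X_a(w_a)\ge c\vartheta^2$. So the right side of \eqref{pin} is at least
\[
 cc_0\theta^{7/5}-\tfrac18|H|^2-C_*\theta^2 .
\]
By Lemma \ref{lem:graph}, $\sum G_a-|s|^2\ge-C\theta^2$. On the support of $U_2$ we may add $\frac12|\nabla\alpha|^2$ to this bound, by \eqref{small}.

Now use $X_a(w_a)\ge-C\theta$, $w_aH_a\ge0$ and $|w|\le C$. They show that \eqref{last} is at least $-C_*(\theta^2+\theta|\nabla\alpha|)$ on the support of $U_2$. Finally $|dw|_{g'}\le C$, so \eqref{beta} gives $|\beta'|_{g'}\le|\beta|+C\theta$. Thus $\Phi$ increases by at most $C_*\theta^{3/2}$. Altogether
\[
 \mathcal E\ge cc_0\theta^{7/5}-C_*\theta^{3/2}\ge|\beta|^4
\]
for small $\theta$.

\subsubsection*{Points with $|\alpha|\le\vartheta$}
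Call a term \emph{negligible} if it is bounded by
\[
 o(1)\big(|H|^2+\theta|dw|^2+m^4\big),
\]
and write $\mathcal N$ for such terms. Recall that $c_0\theta|w|\le|H|$. The terms $|U_2-U_1|^2_{g'}$ and $(\delta^{(K)}-\delta)U_1$ are negligible. So is $\theta\Lambda|\alpha|^3|dw|$, because $|\alpha|^3\le2\vartheta^2|dw|+8|\beta|^3$. Hence $\theta\sum X_a(w_a)$ may be replaced by $\theta\la\alpha,dw\ra$.

Put $\mathcal K=\min(|\nabla\alpha|,|\hn\alpha|)$. Both connections are metric, so $|\alpha||d\mu_\alpha|\le2\gamma c_0\mathcal K$. With \eqref{small} and $\la w,H\ra\ge0$, we find
\begin{equation}\label{U2}
 2\delta^{(K)}U_2\ge2\theta(\mu_\alpha-c_0)\big(\la\alpha,dw\ra-\la w,s\ra\big)-C\gamma|H|\mathcal K-\mathcal N .
\end{equation}

The function $\Phi(g,\cdot)$ has gradient $2\mu_\beta\beta$ and Hessian bounded by $C\Lambda$. Also $\la Y,\omega w\ra=-\la w,s\ra$. Therefore \eqref{beta} gives
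\begin{equation}\label{energy}
 \Phi(g,\beta')-\Phi(g,\beta)\le2\theta\mu_\beta\big(\la Y,dw\ra-\la w,s\ra\big)+\mathcal N .
\end{equation}
Since $\mu$ is nondecreasing and $dw=\alpha-Y$,
\begin{equation}\label{mono}
\begin{split}
 2\la\mu_\alpha\alpha-\mu_\beta Y,dw\ra&=(\mu_\alpha+\mu_\beta)|dw|^2+(\mu_\alpha-\mu_\beta)(|\alpha|^2-|Y|^2)\\
 &\ge\mu_\beta|dw|^2 .
\end{split}
\end{equation}

Next we claim that, for a constant $c_2>0$ of the type $c$,
\begin{equation}\label{release}
 \tfrac14\theta\mu_\beta|dw|^2+\Phi(g,\beta')-\Phi(g',\beta')\ge c_2\mu_\beta|\beta|^4-o(\e^4).
\end{equation}
The difference of the two $\Phi$'s is nonnegative. So the claim is clear if $|\beta|\le\sqrt\theta\,\e$. It is also clear if $|dw|\ge c|\beta|$, because $|\beta|^2\le r\theta$. In the remaining case, with $c$ small, \eqref{beta} gives $\beta'=\beta+o(|\beta|)$, and $|X-Y|\le2c|\beta|$. Since $\sum_a|\beta(Y_a)|^2=\sum\la\beta_i,\beta_j\ra^2\ge|\beta|^4/r$, we get
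\[
 |\beta'|^2_g-|\beta'|^2_{g'}=\sum_a|\beta'(X_a)|^2\ge|\beta|^4/2r .
\]
The relevant values of $\mu$ are at least $\mu_\beta/2$, and the claim follows.

Combining \eqref{sum}, \eqref{last}, \eqref{pin} and \eqref{U2}--\eqref{release}, we arrive at
\begin{equation}\label{master}
 \mathcal E\ge\mathcal G-\mathcal B+\tfrac78|H|^2+\tfrac34\theta\mu_\beta|dw|^2+c_2\mu_\beta|\beta|^4-C\gamma|H|\mathcal K-\mathcal N,
\end{equation}
where
\begin{align*}
 \mathcal G&=\sum G_a-|s|^2-2\delta U_1+2\theta c_0\la w,s\ra,\\
 \mathcal B&=C_1\theta^{-2}|\beta|^8+2\theta|\mu_\beta-\mu_\alpha||w||s| .
\end{align*}
We take $\gamma$ so small that $C\gamma|H|\mathcal K\le\frac14\mathcal K^2+\frac18|H|^2$.

From \eqref{divU} and \eqref{small},
\[
 |\delta U_1|\le Cm|\alpha|\big(|H|+|\nabla\alpha|+m^2+m|\alpha|\big),
\]
and $U_1$ is supported where $|\alpha|\le3L\e$. This gives the crude bound
\begin{equation}\label{crude}
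 \mathcal G\ge\tfrac14\mathcal K^2-\tfrac18|H|^2-C(|\beta|+L\e)^4 .
\end{equation}
There are three cases.

\smallskip\noindent\emph{Case 1: $|\beta|\ge L\e$.}
Then $\mu_\beta=\Lambda$. The second term of $\mathcal B$ vanishes unless $|\alpha|\le|\beta|/2$. In that event $|dw|\ge|\beta|/2$, and the term is at most $C\ell\theta\Lambda|dw|^2\le\frac14\theta\mu_\beta|dw|^2$. The first term of $\mathcal B$ and the last term of \eqref{crude} together cost at most $(r^2C_1+16C)|\beta|^4$. We choose $\Lambda$ so that this is at most $\frac12c_2\Lambda|\beta|^4$.

\smallskip
In the other two cases $|\beta|\le L\e$, and then $\mathcal B$ is negligible. Its first term is $O(\e^6)$. For the second, the properties of $\mu$ give $|\mu_\beta-\mu_\alpha||\beta|\le C\Lambda|dw|$, so the term is at most $C_*\e|H||dw|$.

\smallskip\noindent\emph{Case 2: $|\beta|\le L\e$ and $|\alpha|\ge2L\e$.}
Then $|dw|\ge L\e$. So the last term of \eqref{crude} is at most $C_*\e^2|dw|^2$, which is negligible.

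\smallskip\noindent\emph{Case 3: $|\beta|\le L\e$ and $|\alpha|\le2L\e$.}
Now $\delta U_1=\delta U(X)$, and $\alpha,\beta,dw,\omega$ are bounded by $C_*\e$. In this case the $O$-constants are of the type $C_*$. We have $\nabla\alpha=\hn\alpha+O(\e^2)$. By \eqref{small} and \eqref{cov},
\begin{multline*}
 \sum G_a-2\delta U_1=\tr(\hn\alpha)^2-\la X^i,\Omega_{ij}X^j\ra\\
 -2\la\omega(X),\delta X\ra-|\omega(X)|^2+O\big(\e^2|\hn\alpha|^2+\e^6\big).
\end{multline*}
By \eqref{flat}, the skew part of $\hn\alpha$ is $\omega\wedge dw$. So the first term is at least $|\hn\alpha|^2-O(\e^2|dw|^2)$. By \eqref{sign}, the second term is at least $-O(\e^3|dw|+\e^6)$. Further,
\[
 \omega(X)=s+O(\e|dw|+\e^4),\qquad\delta X=H-s+O(\e^4).
\]
So the third and fourth terms add up to $|s|^2-2\la H,s\ra$, with error $O\big((|H|+\e^2)(\e|dw|+\e^4)\big)$. Finally \eqref{h} gives $\la H-\theta c_0w,s\ra=O(\e^2|H|^2/\theta)$.

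Since $\e\le\theta$, these errors are negligible, apart from $O(\e^2|\hn\alpha|^2)$, which is absorbed by $|\hn\alpha|^2$. For instance, $\e^3|dw|\le\e^{3/2}|dw|^2+\e^{9/2}$. Thus $\mathcal G\ge\frac12\mathcal K^2-\mathcal N$.

\smallskip
In all three cases \eqref{master} yields
\[
 \mathcal E\ge\tfrac12|H|^2+\tfrac12\theta c_0|dw|^2+\tfrac12c_2c_0|\beta|^4-\mathcal N .
\]
This proves \eqref{goal} with $c_1=\min(1,c_2c_0/4)$, and completes the proof of Proposition \ref{prop:step}.\qed

\subsection{Proof of Theorem B}
Take $c_0=\min(1,\eta/3)$ and $T=\lambda^2/(4c_1c_0)$. Apply Proposition \ref{prop:step} with $c_0/2T$ in place of $\eta$, with $\theta^2\le T$, and with $\e=\theta$. The state $(g_0,\xi_0,\sigma_0)$ is tame, and $F(|\beta_{\sigma_0}|^2)\le c_0$. Iterate $N$ times, where $N$ is a power of $2$ with $T\le N\theta^2\le2T$. The resulting states satisfy
\[
 S(g_k,\xi_k)-F(|\beta_k|^2_{g_k})\ge S(g_0,\xi_0)-2c_0+c_1\theta^2\sum_{j<k}|\beta_j|^4_{g_j}.
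\]
Letting $\e$ vary in $(0,\theta]$ joins each pair $(g_k,\xi_k)$ to the next. Along these paths $g\ge g_0$ and $S\ge S(g_0,\xi_0)-2c_0$.

After parallel transport by $D$ along an integral curve of a section $x$, a metric $\sigma$ becomes a curve in the symmetric space of inner products. Its speed is $|\beta_\sigma(x)|$. This space is a Hadamard manifold, so its distance function is convex. The fibrewise geodesic midpoint $\sigma''$ of two metrics therefore satisfies $|\beta_{\sigma''}|\le\frac12(|\beta_\sigma|+|\beta_{\sigma'}|)$. Taking midpoints repeatedly, we obtain from $\sigma_0,\dots,\sigma_{N-1}$ a metric $\sigma$ with
\[
 |\beta_\sigma|^4_{g_N}\le\frac1N\sum_{j<N}|\beta_j|^4_{g_N}\le\frac1N\sum_{j<N}|\beta_j|^4_{g_j}.
\]
Since $c_1Tt^2\ge\lambda t-c_0$ for all $t$, it follows that
\[
 S(g_N,\xi_N)\ge S(g_0,\xi_0)-3c_0+\lambda|\beta_\sigma|^2_{g_N}.
\]
Reparametrizing the concatenated path by $[0,1]$ proves Theorem B.\qed

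\section{The singular case}\label{sec:sing}

\subsection{The conormal spaces}
From now on, $A$ is an almost Lie algebroid over a closed manifold $M$ of dimension $n$. An ordinary connection $\tilde\nabla$ on $A$ determines the basic $A$-connections
\[
 D_XY=[X,Y]+\tilde\nabla_{\rho Y}X,\qquad D_Xu=[\rho X,u]+\rho\tilde\nabla_uX
\]
on $A$ and $TM$, cf.\ \cite{ELW}. The anchor is parallel for them. Hence the closed sets
\[
 M_k=\{\operatorname{rank}\rho\le k\}
\]
are invariant. On the conormal spaces $\ker\rho^*\subset T^*M$, the dual connection $D_X$ agrees with the Lie derivative along $\rho X$. It preserves these spaces, is flat on them, and is there independent of $\tilde\nabla$.

For a smooth metric $\sigma$ on $T^*M$, define
\[
 \|\beta_\sigma\|(m)=\sup\Big\{\frac{|(D_x\sigma)(p,p)|}{2|x|_g\,\sigma(p,p)}\ \Big|\ 0\ne x\in A_m,\ 0\ne p\in\ker\rho^*_m\Big\},
\]
with value $0$ if $\ker\rho^*_m=0$. This function is upper semicontinuous. For a convex combination of two metrics, it is at most the larger of the two values.

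\begin{lemma}\label{lem:cut}
Every neighbourhood of $M_k$ supports a smooth function $0\le\chi\le1$ that equals $1$ near $M_k$ and whose first and second derivatives along $A$ are arbitrarily small.
\end{lemma}

\begin{proof}
The function $f=|\bigwedge^{k+1}\rho|^2$ vanishes exactly on $M_k$. Since $\rho$ is parallel, its first and second derivatives along $A$ are bounded by $Cf$. Take $\chi=\chi_0(R^{-1}\log f)$ with $R$ large, where $\chi_0=1$ on $(-\infty,-2]$ and $\chi_0=0$ on $[-1,\infty)$.
\end{proof}

\begin{lemma}\label{lem:smooth}
An $A$-smooth section over $\Sigma=M_k\setminus M_{k-1}$ with compact support can be approximated in $C^2$ by restrictions of smooth sections on $M$ that vanish near $M_{k-1}$. This also holds for compact continuous families.
\end{lemma}

\begin{proof}
At a point of $\Sigma$, choose $k$ sections with independent anchors, and flow out a transversal along them. This gives coordinates $(y,z)\in\R^k\times\R^{n-k}$ in which $\Sigma$ is a union of plaques $\{z=\text{const}\}$. Along $\Sigma$, the image of $\rho$ is tangent to these plaques. An $A$-smooth function $u$ is then a continuous family of smooth functions of $y$. It is approximated by $\sum\chi_j(z)u(y,z_j)$, for a fine partition of unity $\chi_j$. Patch these approximations with a fixed partition of unity on $M$.
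\end{proof}

\subsection{Induction over the strata}
\begin{proposition}\label{prop:strata}
For every smooth metric $g_0$ on $A$ and all $\lambda,\eta>0$, there is a smooth triple $(g,\xi,\sigma)$ on $M$ with $g>g_0$ and
\[
 S(g,\xi)>\Sc_{g_0}-\eta+\lambda\|\beta_\sigma\|^2 .
\]
\end{proposition}

\begin{proof}
Call a triple \emph{admissible} at a point if $g>g_0$ and $S>\Sc_{g_0}-\eta$ there. Call it \emph{good} if the displayed inequality holds as well. Both conditions are open. A slight enlargement of $g_0$, with $\xi=0$ and any $\sigma$, is admissible on $M$.

Suppose that a smooth triple is admissible on $M$ and good on $M_{k-1}$. We modify it to be good on $M_k$ too. By semicontinuity it is good, with a uniform margin, on a compact neighbourhood $U$ of $M_{k-1}$. If $k=n$ there is nothing to do.

Embed $\Sigma=M_k\setminus M_{k-1}$ into the Grassmann bundle of $(n-k)$-planes in $T^*M$ by $m\mapsto\ker\rho_m^*$, and let $Z$ be the closure of the image. Every plane in $Z$ lies in a conormal space, and $\Sigma$ is open in $Z$. Lift the anchor horizontally by $D$. The lifted flows preserve $\Sigma$, and hence $Z$. Since $D$ is flat on the conormal spaces, the pull-back of $A$ is an almost Lie algebroid over $Z$, and the tautological bundle $E$ is a representation.

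Apply Theorem B on $Z$ to $(g,\xi)$, with a loss smaller than all the margins. It gives a path $(g_t,\xi_t)$, $t\in[0,1]$, and a metric $\tau$ on $E$. Along this path keep the metric $\sigma|_E$. For $t\in[1,2]$, keep $(g_1,\xi_1)$ and interpolate linearly from $\sigma|_E$ to $\tau$. We obtain a path of triples on $Z$ that is
\begin{itemize}
\item admissible everywhere, for all $t$;
\item good over $U$, for all $t$;
\item good everywhere at $t=2$.
\end{itemize}
By openness, we may take this path smooth in $t$ and constant near its ends. Over $\Sigma$, extend the metrics on $E$ to $T^*M$ by keeping $\sigma$ on the $\sigma$-orthogonal complement.

Let $\chi$ be a cutoff for $M_{k-1}$ supported in $U$, as in Lemma \ref{lem:cut}. Substitute $t=2u(1-\chi)$, with a parameter $u\in[0,1]$. The derivatives of $\chi$ change $S$ and $\|\beta\|$ by arbitrarily little. We get a family of triples on $M_k$ that is admissible for all $u$ and good for $u=1$. It coincides with the original triple near $M_{k-1}$, and also for $u=0$.

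By Lemma \ref{lem:smooth}, we may replace it by a smooth family, defined on a neighbourhood of $M_k$ in $M$, with the same properties. By compactness, this family is admissible on a smaller neighbourhood of $M_k$. Finally substitute for $u$ a cutoff for $M_k$ supported in that neighbourhood, again from Lemma \ref{lem:cut}. The resulting smooth triple is admissible on $M$ and good on $M_k$.
\end{proof}

\section{The descent theorem}\label{sec:descent}

\subsection{Degenerating metrics}
For a positive semidefinite form $a$ on the dual of a vector space, $a^{-1}$ denotes the induced metric on the range of $a$.

\begin{lemma}\label{lem:limit}
On a Euclidean space, let $c_\nu\to c$ be skew brackets, and let $0<a_\nu\le1$ be symmetric matrices converging to $a$. Let $\h$ be the range of $a$. If $\h$ is closed under $c$, then
\[
 \limsup\kappa(c_\nu,a_\nu^{-1})\le\kappa(\h,a^{-1}).
\]
Otherwise $\kappa(c_\nu,a_\nu^{-1})\to-\infty$.
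\end{lemma}

\begin{proof}
Pass to a subsequence along which orthonormal eigenbases of $a_\nu$ converge, and let $\lambda_i$ be the eigenvalues. In the rescaled basis the structure constants are $\tilde c_{ij}^k=(\lambda_i\lambda_j/\lambda_k)^{1/2}c_{ij}^k$. Then $\kappa$ is the sum of the terms $-\lambda_i(c_{ij}^j)^2$ and of one term for each triple of distinct indices, namely
\begin{equation}\label{triple}
 -\tfrac12\big(\tilde c_{ij}^k-\tilde c_{jk}^i-\tilde c_{ki}^j\big)^2+2\lambda_kc_{jk}^ic_{ki}^j .
\end{equation}
This expression is symmetric in the triple. So the terms involving an index with $\lambda_k\to0$ have nonpositive upper limit. The other terms converge to those of $\kappa(\h,a^{-1})$. If $\h$ is not closed under $c$, then some $c_{ij}^k$ has nonzero limit while $\lambda_k\to0$ and $\lambda_i,\lambda_j\not\to0$. The corresponding term \eqref{triple} tends to $-\infty$.
\end{proof}

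\subsection{Proof of Theorem A}
We prove the inequality for almost Lie algebroids. Take $(g,\xi,\sigma)$ from Proposition \ref{prop:strata}, with $\lambda=rn$ and with $\eta/3$ in place of $\eta$. Give $TM$ the dual metric $\sigma^{-1}$, and let $\beta$ be the symmetric part of the basic connection on all of $TM$.

\subsubsection*{Choice of the connection}
Changing $\tilde\nabla$ changes $D_x$ by an arbitrary map $TM\to\operatorname{im}\rho$. At a given point we can therefore arrange that $\beta(x)$ equals its compression to $(\operatorname{im}\rho)^\perp$. Then $|\beta|^2\le rn\|\beta_\sigma\|^2$ at that point. The inequality
\begin{equation}\label{good}
 S(g,\xi)-|\beta|^2>\Sc_{g_0}-\eta/3
\end{equation}
is open in the point and convex in $\tilde\nabla$. A partition of unity gives a connection for which it holds on all of $M$.

\subsubsection*{A transitive algebroid}
Let $B=A\oplus TM$, with anchor $(x,u)\mapsto\rho x+u$. Use the given brackets on the two summands, and set
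\[
 [X,u]=D_Xu-\tilde\nabla_uX .
\]
This makes $B$ an almost Lie algebroid. Give it the metric $g\oplus\e^{-2}\sigma^{-1}$. Let its operator $\delta$ be that of $(g,\xi)$ on $A$, and a fixed divergence operator on $TM$.

Take orthonormal frames $e_i$ of $A$ and $u_a$ of $(TM,\sigma^{-1})$. As $\e\to0$, the structure functions of the frame $(e_i,\e u_a)$ converge uniformly. In the limit, the $u_a$ span an abelian ideal on which $A$ acts by $D$. By \eqref{frame} and \eqref{ideal}, the weighted scalar curvature of $B$ is
\[
 S_B=S(g,\xi)-|\beta|^2+O(\e).
\]

Let $K_\e$ be the kernel of the anchor of $B$, with the induced metric. It is an ideal. Its orthogonal complement is isomorphic to $TM$, and so defines a Riemannian metric $\bar g$ and, by restriction of $\delta$, a one-form $\bar\xi$ on $M$. Apply \eqref{frame} and \eqref{ideal} to a frame adapted to $K_\e$. Sections of $K_\e$ act trivially on functions, so the terms not belonging to $S(\bar g,\bar\xi)$ or to $\kappa(K_\e)$ are nonpositive. Hence
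\begin{equation}\label{down}
 S(\bar g,\bar\xi)\ge S_B-\kappa(K_\e).
\end{equation}

\subsubsection*{The kernel}
The map $x\mapsto(x,-\rho x)$ identifies $K_\e$ with $A$. Under it the metric becomes $g+\e^{-2}\rho^*\sigma^{-1}$, and the bracket becomes the tensor
\[
 [X,Y]+\tilde\nabla_{\rho Y}X-\tilde\nabla_{\rho X}Y .
\]
This tensor is independent of $\e$, and restricts to the bracket of $\g_m$.

Suppose that $\kappa(K_{\e_\nu})>\varphi+\eta/3$ at points $m_\nu$, for some sequence $\e_\nu\to0$. Pass to a subsequence so that $m_\nu\to m$ and the inverse metrics converge to some $a\le g_0^{-1}$. The range $\h$ of $a$ lies in $\g_m$, and $a^{-1}\ge g_0|_\h$. By Lemma \ref{lem:limit}, $\h$ is a subalgebra and
\[
 \varphi(m)+\eta/3\le\kappa(\h,a^{-1})\le\kappa_{g_0}(m).
\]
This is a contradiction. So $\kappa(K_\e)\le\varphi+\eta/3$ for small $\e$. Together with \eqref{good} and \eqref{down}, this gives
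\[
 S(\bar g,\bar\xi)>\Sc_{g_0}-\varphi-\eta .
\]

\subsubsection*{Positivity}
If $\Sc_{g_0}>\varphi$, we can arrange $S(\bar g,\bar\xi)>0$. For every nonzero smooth $f$, integration by parts gives
\[
 \int_M\big(4|df|^2+\Sc_{\bar g}f^2\big)=\int_M\big(|2df+f\bar\xi|^2+S(\bar g,\bar\xi)f^2\big)>0 .
\]
For $n\ge3$ we have $4\le4(n-1)/(n-2)$, so the conformal Laplacian is positive. Its first eigenfunction defines a conformal metric of positive scalar curvature. For $n=2$, the Gauss--Bonnet theorem shows that each component is a sphere or a projective plane. The case $n\le1$ cannot occur. The last assertion of Theorem A follows from Lemma \ref{lem:iso} below.\qed

\section{Examples}\label{sec:ex}

\subsection{Isotropy and sharpness}
\begin{lemma}\label{lem:iso}
Let $\g_m$ be a Lie algebra. If it contains no $\su(2)$, then $\kappa_g(m)=0$. If $g|_{\g_m}$ is bi-invariant, then $\kappa_g(m)$ is the scalar curvature of $\g_m$.
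\end{lemma}

\begin{proof}
Suppose $\h$ contains no $\su(2)$, and let $\mathfrak u$ be the kernel of $\tr\circ\ad$. This is a unimodular ideal of codimension at most one. By \eqref{ideal}, $\kappa(\h)\le\kappa(\mathfrak u)=\Sc(\mathfrak u)$. The simply connected group of $\mathfrak u$ is diffeomorphic to a Euclidean space. By the theorem of B\'erard-Bergery \cite{BB}, every left invariant metric on such a group has nonpositive scalar curvature.

In the bi-invariant case, the $c_{ij}^k$ are totally skew. Then \eqref{triple} is at most $\frac12(\lambda_i+\lambda_j+\lambda_k)(c_{ij}^k)^2\le\frac32(c_{ij}^k)^2$. Equality holds when all $\lambda_i$ equal $1$.
\end{proof}

Let $A=TM\times\g$ with $\g$ compact, and give it the product of a metric on $M$ and a bi-invariant metric. The hypothesis $\Sc_{g_0}>\kappa_{g_0}$ then says precisely that $M$ has positive scalar curvature. A flat torus shows that the strict inequality cannot be relaxed.

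\subsection{Lie groupoids}
A metric on the Lie algebroid of a groupoid $\mathsf G$ is the same as an invariant family of metrics on the target fibres, and the scalar curvatures correspond. We obtain the counterpart of the vanishing theorems of Connes and Zhang in the setting of \cite{PPT}.

\begin{corollary}
Let $\mathsf G$ be a Lie groupoid over a closed manifold $M$, not necessarily Hausdorff or unimodular. Assume that no isotropy group has a subgroup locally isomorphic to $SU(2)$, and that the target fibres carry an invariant family of metrics of positive scalar curvature. Then $M$ has a metric of positive scalar curvature. In particular:
\begin{itemize}
\item[$i)$] if $M$ is spin, then $\hat A(M)=0$;
\item[$ii)$] if $M$ is connected and oriented, then its fundamental class vanishes in $H_n(B\pi_1M;\mathbb Q)$.
\end{itemize}
\end{corollary}

Here $i)$ is Lichnerowicz's theorem. Statement $ii)$ is the theorem of \cite{OA}, valid for all closed connected oriented manifolds of positive scalar curvature.

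The isotropy condition holds whenever the isotropy is solvable. Examples are the logarithmic tangent bundles of normal crossing divisors and the cotangent algebroids of log symplectic manifolds. Theorem A also applies to cotangent algebroids of Poisson manifolds that admit no symplectic groupoid.

\subsection{Foliations}
For a regular foliation $\mathcal F\subset TM$, the isotropy is zero. Theorem A then says that a leafwise metric of positive scalar curvature forces a metric of positive scalar curvature on $M$. For instance, the total space of a flat bundle with closed fibres over a closed manifold of positive scalar curvature has such a metric, whatever the holonomy group of diffeomorphisms.

Finally, let a singular foliation in the sense of \cite{AS} be generated by vector fields $V_1,\dots,V_r$. Write $[V_i,V_j]=\sum c_{ij}^kV_k$, with $c$ skew in $i,j$. These data define an almost Lie algebroid on $M\times\R^r$, to which Section \ref{sec:descent} applies. By \eqref{frame}, its scalar curvature for the standard metric is
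\[
 \kappa(c)+\sum_i\big(2V_i(\tau_i)-\tau_i^2\big),\qquad\tau_i=\sum_jc_{ij}^j .
\]
If this function exceeds a continuous upper bound for $\kappa_g$, then $M$ has a metric of positive scalar curvature. When all leaves have dimension at least $r-2$, the isotropy has dimension at most two and $\kappa_g=0$, so positivity of the function suffices.

\end{document}
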